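# An equivalent kernel for the log-concave maximum likelihood estimator in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seregin and Wellner (2010) conjectured that in dimension $d>4$ the maximum likelihood estimator $\hat p_n$ of a log-concave density $p_0$ has pointwise error of order $n^{-1/d}$, and so falls short of their minimax rate $n^{-2/(d+4)}$. We find the leading term of the error.

Let $d\ge5$ and suppose that $\log p_0$ is locally $\beta$-Hölder, $2<\beta<5/2$, with nonsingular Hessian. Then $\log\hat p_n$ and its gradient agree to first order, locally uniformly, with a deterministic smoothing of $\log p_0$. The kernel is that of a smoothing spline, and the bandwidth has order $n^{-1/(2d)}$. This gives the exact rates $n^{-\beta/(2d)}$ for the density and $n^{-(\beta-1)/(2d)}$ for the mode.

At smoother densities the two errors are at most $n^{-5/(4d)+o(1)}$ and $n^{-3/(4d)+o(1)}$. These are smaller than the local minimax rates when $d\le6$ and $d\le11$, respectively. The proofs rest on a large-scale regularity theory for the likelihood equations.

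## 1. Introduction and background

### 1.1. Log-concave density estimation

Let $X_1,\dots,X_n$ be independent with density $p_0=e^{-g_0}$ on $\mathbb R^d$, where $g_0$ is convex. Cule, Samworth and Stewart (2010) showed that for $n>d$ there is almost surely a unique maximum likelihood estimator (MLE) $\hat p_n=e^{-\hat g_n}$. The function $\hat g_n$ minimizes
$$\sum_{i=1}^n g(X_i)+n\int e^{-g}\tag{1.1}$$
over closed convex $g$. It is a maximum of finitely many affine functions on the convex hull of the data, and is $+\infty$ elsewhere.

For $d=1$, uniform rates are due to Dümbgen and Rufibach (2009) and pointwise limit laws to Balabdaoui, Rufibach and Wellner (2009). The pointwise error there has order $n^{-2/5}$ wherever $g_0''>0$, however smooth $g_0$ may be. For $d\ge2$, global Hellinger rates were obtained by Kim and Samworth (2016), Carpenter et al. (2018) and Kur, Dagan and Rakhlin (2019).

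The local problem was posed by Seregin and Wellner (2010). At points of positive curvature they proved local minimax lower bounds of order $n^{-2/(d+4)}$ for the density and $n^{-1/(d+4)}$ for the mode. From an entropy calculation they conjectured that for $d>4$ the MLE has the larger pointwise error $n^{-1/d}$.

### 1.2. Local behavior when $d\ge5$

We show that in these dimensions the MLE acts as a fourth-order kernel smoother with bandwidth of order
$$h_n=n^{-1/(2d)}.$$
The conjectured error $n^{-1/d}=h_n^2$ is the bias bound for this smoother when $g_0$ has only two derivatives. Any further Hölder smoothness reduces the error by a power of $n$, in contrast with the case $d=1$.

The closest earlier work concerns convex regression. Kur, Gao, Guntuboyina and Sen (2024) showed that least squares has worst-case integrated squared error $n^{-2/d}$, up to logarithms, for $d\ge5$. Cheng and Zhang (2026) study a fixed strongly convex regression function on a cube. For a Lipschitz Hessian they prove that the integrated risk has order $h_n^5$, up to a factor $n^{o(1)}$ when $d=5$. For a $\gamma$-Hölder Hessian their bound contains the term $h_n^{4+4\gamma/(4+\gamma)}$. Several ingredients of our analysis appear in their paper: the scale $h_n$, the functional $\int(\det D^2g)^{1/d}$, a periodic auxiliary problem, a positive semidefinite dual measure, and the improvement of estimates over successive scales. The new points here are the identification of the error itself, the sharp order $h_n^{4+2\gamma}$ of its square for $\gamma<1/2$, and the regularity theory which controls values and gradients at every point.

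We also borrow from other sources. Equivalent kernels go back to Silverman (1984). Matrix-valued measures were used as multipliers for convexity constraints by Lions (1998). Testing a solution against local model solutions, with a div–curl identity to handle products, is the method of Murat and Tartar; see Tartar (2009). Our iteration over scales follows the pattern of Avellaneda and Lin (1987), Armstrong and Smart (2016) and, for optimal matching, Goldman, Huesmann and Otto (2021).

Section 2 states the results and what remains open. Section 3 contains the proofs.

## 2. Main results

### 2.1. Definitions and basic properties

Throughout, $d\ge5$. We assume the following on some open set $U$.

- **(A.1)** $g_0$ is finite and twice differentiable on $U$, and $\Sigma=D^2g_0$ is Hölder continuous on $U$ with exponent $\beta-2\in(0,1]$.
- **(A.2)** $\Sigma(x)$ is positive definite for all $x\in U$.

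Outside $U$, only log-concavity is required.

Let $K$ be the radial function with Fourier transform $(1+|\cdot|^4)^{-1}$, that is, the fundamental solution of $1+\Delta^2$. The function $K$ and its derivatives of order at most three are integrable and decay exponentially at infinity. Convolution with $K$ preserves quadratic polynomials. The one-dimensional marginal of $K$ is Silverman's spline kernel
$$\tfrac12e^{-|t|/\sqrt2}\sin\big(|t|/\sqrt2+\pi/4\big).\tag{2.1}$$

The bandwidth involves one constant, which depends only on $d$.

**Proposition 2.1.** *Let $\Pi$ be a Poisson process of unit intensity on the torus $\mathbb T$ of side $2\ell$. As $\ell\to\infty$,*
$$\frac1{d\,|\mathbb T|}\sup\Big\{-\sum_{X\in\Pi}w(X):\ w\in C^2(\mathbb T),\ \int w=0,\ I+D^2w\ge0\Big\}$$
*converges in probability to a constant $\kappa\in(0,\infty)$.*

Put $\kappa'=(1-1/d)\kappa$. For $x\in U$ define
$$B_n(x)=\kappa'^{\,1/4}\,\frac{(\det\Sigma(x))^{1/(4d)}}{(np_0(x))^{1/(2d)}}\,\Sigma(x)^{-1/2},\qquad 
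\mathcal K_nF(x)=\int_{|y|\le\log^2n}K(y)F\big(x+B_n(x)y\big)\,dy .$$
The truncation serves only to keep the argument of $F$ inside $U$.

### 2.2. The equivalent kernel

**Theorem 2.2.** *Assume (A.1) and (A.2) with $2<\beta<5/2$. There is $\eta=\eta(d,\beta)>0$ such that for every compact $D\subset U$, with probability tending to one,*
$$\sup_{x\in D}\big|\hat g_n(x)-\mathcal K_ng_0(x)\big|\le h_n^{\beta+\eta},\qquad
\sup_{x\in D}\ \sup_{v\in\partial\hat g_n(x)}\big|v-\mathcal K_n\nabla g_0(x)\big|\le h_n^{\beta-1+\eta}.$$

Although the MLE smooths over distance $h_n$, its affine pieces are hardly larger than the spacing $n^{-1/d}$ of the data.

**Theorem 2.3.** *Assume (A.1) and (A.2). Let $D\subset U$ be compact and $\tau>0$. With probability tending to one, every segment that meets $D$ and on which $\hat g_n$ is affine has length at most $n^{-1/d+\tau}$.*

### 2.3. Rates for the density and the mode

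**Corollary 2.4.** *Assume (A.1) and (A.2), and let $D\subset U$ be compact. Let $\hat x_n$ be any mode of $\hat p_n$. In the statements about $\hat x_n$, assume that the mode $x_*$ of $p_0$ lies in $U$.*

1. *If $\beta<5/2$, then $\sup_D|\hat p_n-p_0|=O_P(n^{-\beta/(2d)})$ and $|\hat x_n-x_*|=O_P(n^{-(\beta-1)/(2d)})$.*
2. *If $\beta\ge5/2$, then $\sup_D|\hat p_n-p_0|=O_P(n^{-5/(4d)+\tau})$ and $|\hat x_n-x_*|=O_P(n^{-3/(4d)+\tau})$ for every $\tau>0$.*

Both rates in part 1 are attained at a single fixed density.

**Corollary 2.5.** *Let $2<\beta<5/2$ and $p_0(x)\propto\exp\{-|x|^2/2-(x_1)_+^\beta\}$. Put $b=\kappa'^{\,1/4}p_0(0)^{-1/(2d)}$. Then, in probability,*
$$n^{\beta/(2d)}\log\frac{\hat p_n(0)}{p_0(0)}\to-\frac{b^\beta}2\,\Gamma(\beta+1)\cos\frac{\pi\beta}4>0,$$
$$n^{(\beta-1)/(2d)}\,\hat x_n\to-\frac{b^{\beta-1}}2\,\Gamma(\beta+1)\cos\frac{\pi(\beta-1)}4\;e_1\ne0 .$$

**Remark 2.6.** The pointwise error is thus polynomially smaller than $n^{-1/d}$ at every fixed density satisfying (A.1) and (A.2). At Gaussian and other smooth densities it is polynomially smaller even than $n^{-2/(d+4)}$ when $d=5,6$. The error of the mode is then polynomially smaller than $n^{-1/(d+4)}$ when $5\le d\le11$. This is compatible with the lower bounds of Seregin and Wellner (2010), whose perturbations are not bounded in $C^\beta$ for $\beta>2$.

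### 2.4. Conjectures about smoother densities

We do not prove that part 2 of Corollary 2.4 is sharp, and we do not obtain a nondegenerate limit law. A fourth-order smoother with bandwidth $h_n$ has standard deviation of order $n^{-1/4}$ and, at smooth densities, bias of order $n^{-2/d}$. We conjecture that the error of the MLE at such densities is $n^{-\min(1/4,\,2/d)+o(1)}$. Corollary 2.4 proves the upper half of this statement for $d=5$.

## 3. Proofs

The likelihood equations can be written in terms of a matrix-valued measure $M$ and the Hessian $H$ of the estimate. Both are positive semidefinite, and $\operatorname{tr}(MH)=0$. We show that local averages of $M$ are close to $\kappa(\det A)^{1/d}A^{-1}$, where $A$ is the local average of $H$. Linearizing this relation produces the operator $\kappa'\Delta^2$.

### 3.1. Preliminaries: heat smoothing

Let $N$ be a large parameter. Constants $c,C$ and those implicit in $\lesssim$ may depend on $d$, on fixed exponents and, in Section 3.5, on $p_0$ and $D$. The symbol $\Lambda$ denotes a power of $\log N$ which may change from line to line.

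A function is *tame* if it is bounded by $N^C(1+|x|)^C$. A measure is tame if its variation on $B(x,1)$ obeys this bound. A term is *negligible* if it is $O(N^{-j})$ for all $j$. We omit negligible terms, which arise from integrating tame quantities against Gaussian or exponential tails. An event is *likely* if its complement has negligible probability.

For symmetric matrices write $A:B=\operatorname{tr}(AB)$, $|A|^2=A:A$ and $A^\circ=A-d^{-1}(\operatorname{tr}A)I$. Repeated indices are summed, and $\partial\partial M=\partial_i\partial_jM_{ij}$. A length $s$ used as a subscript on a field denotes Gaussian smoothing, $F_s=e^{s^2\Delta}F$. Comparison of Gaussian kernels gives
$$s|\nabla F_s|\lesssim|F|_{2s},\qquad F_s(x)\lesssim F_{2s}(y)\quad\text{if }F\ge0,\ |x-y|\le s.\tag{3.1}$$

**Lemma 3.1.**

1. *Let $w\in C^2(\mathbb R^d)$ and its derivatives be tame, with $D^2w\ge-3I$. Put $\nu=\Delta w+3d$. Then $s\mapsto s\nu_s(x)$ is nondecreasing, and*
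$$|D^2w_s|\lesssim1+\nu_s,\qquad s^{-2}|w-w_s|+s^{-1}|\nabla w-\nabla w_s|\lesssim1+\nu_{2s}.$$
2. *Suppose that $z+C|\cdot|^2$ is convex on $B(x,\sqrt t)$, the value $+\infty$ being allowed, and that $|z(x)|\ge t$. Then $|z|\ge t/4$ on a subset of this ball of measure at least $ct^{d/2}$.*

*Proof.* 1. Let $u\ge0$ be the convex function $w+3|\cdot|^2/2$ minus its tangent plane at $x$, so that $\Delta u=\nu$. If $V\sim N(0,2I)$, then $s\nu_s(x)=\frac12\mathbb E[V\cdot\nabla u(x+sV)]$, which is nondecreasing by convexity. Hence $u_s(x)=2\int_0^st\nu_t(x)\,dt\le2s^2\nu_s(x)$. Also $|D^2u_s|\le\nu_s$ and $s|\nabla u_s|\lesssim u_{2s}$.

2. Take $a=c\sqrt t\le\sqrt t/2$ with $Ca^2\le t/100$. If $z(y)\ge t/3$ at some $y\in B(x,a)$, convexity of $z+C|\cdot-y|^2$ gives $z\ge t/4$ on half of $B(y,a)$. Otherwise $z(x)\le-t$ and $z\le t/3$ on $B(x,a)$. Convexity then gives $z\le-t/4$ on $B(x,a/2)$. ∎

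For symmetric matrix fields $m,k$, and with $\bar s=(r^2-s^2)^{1/2}$, define the vector fields
$$J^i(m,k)=\partial_lm_{ij}\,k_{jl}-\partial_lm_{lj}\,k_{ji}+\partial_lm_{li}\operatorname{tr}k,\qquad
\mathcal J_r(m,k)=4\int_0^r[J(m_s,k_s)]_{\bar s}\,s\,ds .$$

**Lemma 3.2.** *Let $m$ and $\partial\partial m$ be tame measures, let $k$ be a tame continuous Hessian, and let $E\in C^1$ and $\nabla E$ be tame. Then*
$$[m:(k+E)]_r-m_r:(k+E)_r=\operatorname{div}\mathcal J_r(m,k)+4\int_0^r\big[\partial_lm_s:\partial_lE_s-(\partial\partial m)_s\operatorname{tr}k_s\big]_{\bar s}\,s\,ds .$$

*Proof.* The derivative of $[m_s:F_s]_{\bar s}$ with respect to $s$ is $-4s[\partial_lm_s:\partial_lF_s]_{\bar s}$. Since $\partial_l(k_s)_{ij}$ is symmetric in all three indices,
$$\operatorname{div}J(m_s,k_s)=\partial_lm_s:\partial_lk_s+(\partial\partial m)_s\operatorname{tr}k_s .$$
Take $F=k+E$ and integrate in $s$. ∎

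### 3.2. States and correctors

Let $\Pi$ be a Poisson process on $\mathbb R^d$ with bounded intensity $\rho$, and put $\xi=\Pi-\rho\,dx$. Let $\mathcal A=\{A:I/2\le A\le2I\}$.

**Definition 3.3.** A *state* with slope $A\in\mathcal A$ on an open set $\Omega$ is a quadruple $(M,w,E,f)$. Here $M$ is a positive semidefinite matrix-valued measure on $\mathbb R^d$, $w\in C^2(\mathbb R^d)$, $E$ is a symmetric $C^1$ matrix field with $|E|\le1$, and $f$ is a bounded function on $\Omega$. We require $M,\partial\partial M,w,\nabla w,D^2w,\nabla E$ to be tame, and
$$H:=A+D^2w+E\ge0\ \text{ on }\mathbb R^d,\qquad\partial\partial M=\xi+f\ \text{ on }\Omega,\qquad\int_\Omega M:H\le C .$$

An exponent $\theta\in(0,1/2)$ is *admissible* if there are bounded numbers $\kappa_\ell$ with the following property, in which $N=\ell$ and $\sigma=\ell^{1-2\theta}$. Uniformly over intensities with $|\rho-1|\le1/\ell$ on $[-\ell,\ell]^d$, it is likely that some state with slope $I$ on $B(0,\ell)$ satisfies, in supremum norm,
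$$|M_s-\kappa_\ell I|+|D^2w_s|\le(\sigma/s)^{1/2}\quad(\sigma\le s\le\ell),\qquad\ell^2|f|+|E|+\ell|\nabla E|\le(\sigma/\ell)^{1/2}.\tag{3.2}$$
We call such a state a *corrector* at scale $\ell$.

For any state we write $\nu=\Delta w+3d$ and $\alpha(s)=s|\nabla M_s|+|D^2w_s|$.

Positivity gives $(M-M'):(H-H')\le M:H+M':H'$ for any two states. The next lemma carries this monotonicity over to local averages.

**Lemma 3.4.** *Let $N^c\le\sigma\le r/2$, $r+|x|\le N^C$ and $t=(\sigma/r)^{1/2}$. Take two states on $B(x,r\log^2N)$, the second marked by primes, each satisfying $r^2|f|+|E|+r|\nabla E|\lesssim t$ there. Suppose that for some constant matrix $B$ with $|B|\le C$,*
$$|M'_s-B|+|D^2w'_s|\lesssim(\sigma/s)^{1/2}\quad\text{on }\mathbb R^d,\qquad\sigma\le s\le r.\tag{3.3}$$
*Then, at $x$,*
$$(M_r-M'_r):(H_r-H'_r)\le-\operatorname{div}\mathcal J_r(M,D^2w)+C\mathcal R,\tag{3.4}$$
*where*
$$\mathcal R=\int_\sigma^r(\sigma/s)^{1/2}[\alpha(s)]_{2\bar s}\frac{ds}{\bar s}+\Lambda t^2[1+\operatorname{tr}M+\nu]_{Cr}.$$
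*If the first state also satisfies a bound of the form (3.3), the right side of (3.4) is $O(\Lambda t^2)$.*

*Proof.* By monotonicity, $[(M-M'):(H-H')]_r(x)\lesssim r^{-d}\le t^2$. Apply Lemma 3.2 with $m=M-M'$, $k=D^2(w-w')$ and the field $A-A'+E-E'$. The noise cancels: $\partial\partial m=f-f'$ on the ball. By (3.1), all terms on the right other than $\operatorname{div}\mathcal J_r(M,D^2w)$ are bounded by a constant times
$$\int_0^r\Big[s|\nabla M_s||D^2w'_s|+s|\nabla M'_s|\big(|D^2w_s|+|D^2w'_s|\big)+t\big(\alpha(s)+\alpha'(s)\big)\Big]_{2\bar s}\frac{ds}{\bar s}.$$

For $s\ge\sigma$ we have $\alpha'(s)+t\lesssim(\sigma/s)^{1/2}$. This range contributes the first term of $\mathcal R$, together with $\int_\sigma^r(\sigma/s)\,ds/\bar s\lesssim\Lambda t^2$.

For $s<\sigma$ we have $\bar s\asymp r$ and $s|\nabla M_s|\lesssim(\operatorname{tr}M)_{2s}$. Lemma 3.1 and tameness give
$$|D^2w_s|\lesssim\min(\sigma/s,N^C)(1+\nu_\sigma).$$
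The same bounds hold for the second state. For that state $\nu'_\sigma\lesssim1$, and $(\operatorname{tr}M')_{2s}$ has mass $O(\sigma^d)$ on each cube of diameter $\sigma$. Summing over such cubes with (3.1), we bound the smoothed bracket by $C\min(\sigma/s,N^C)[1+\operatorname{tr}M+\nu]_{Cr}$. Integration in $s$ gives the second term of $\mathcal R$.

If both states satisfy (3.3), the same estimates apply to $\operatorname{div}\mathcal J_r(M,D^2w)$, and $\mathcal R\lesssim\Lambda t^2$. ∎

We obtain correctors from a penalized problem on the torus $\mathbb T=[-\ell,\ell)^d$. Let $N=\ell$ and
$$q=\ell^a,\qquad s_1=\frac{\ell\log\ell}q,\qquad\omega(S)=q^{C_1}S^{1/2}\ell^{-1/4}.$$
Here $C_1=C_1(d)$ is large, and $a>0$ is any fixed exponent with $q^{C_1+1}\le\ell^{1/5}$.

**Lemma 3.5.** *Suppose that $|\rho-1|\le1/\ell$ on $\mathbb T$, and extend $\xi$ periodically. On a likely event there is a periodic quadruple $(M,w,E,f)$ with $|w|\le C\ell^2$ which is a state with slope $I$ on every ball of radius $\ell$.*

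*Moreover, for each deterministic $S\in[\ell^{-1/2},C]$ there is $\kappa_\ell(S)\in[c,C]$, independent of $\rho$, such that on a likely event the bound $|w|\le S\ell^2$ implies*
$$|M_s-\kappa_\ell(S)I|+|D^2w_s|+\ell^{-2}|w_s|+\ell^2|f|+|E|+\ell|\nabla E|\le\omega(S),\qquad s\ge s_1.\tag{3.5}$$

*Proof.* Let $P$ be the projection onto trigonometric polynomials of degree at most $q$ in each variable. Let $\mathcal E$ be the space of symmetric matrix fields with $PE=E$ and $\int\operatorname{tr}E=0$. For mean-zero $w\in C^2(\mathbb T)$ and $E\in\mathcal E$ put
$$v=(\Delta Pw,E),\qquad\mathcal I(w,E)=\xi(w)+\tfrac12\|v\|_2^2 .$$
Let $\Phi$ be the infimum of $\mathcal I$ subject to $H=I+D^2w+E\ge0$. Let $\Phi_S$ be the infimum over the smaller set $\mathcal C_S$ on which also $|w|\le S\ell^2$ and $|E|\le1$. By strong convexity, $v$ converges along minimizing sequences in $\mathcal C_S$ to some $v^S$, and
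$$\mathcal I\ge\Phi_S+\tfrac12\|v-v^S\|_2^2\quad\text{on }\mathcal C_S.\tag{3.6}$$

*Step 1: size of the infimum.* A mean-zero periodic function with $D^2w\ge-2I$ satisfies $|\nabla w|\lesssim\ell$ and $|w|\lesssim\ell^2$. Bounded Lipschitz convex functions on the unit cube have uniform metric entropy $O(\epsilon^{-d/2})$ (Bronshtein, 1976). Since $d>4$, Dudley's entropy bound shows that the expected supremum of the centered empirical mean of $j$ points over this class is $O(j^{-2/d})$. Rescaling gives, for constant intensity near one,
$$\mathbb E\sup_{\mathcal C_S}|\xi(w)|\lesssim\ell^d.\tag{3.7}$$

For the opposite bound, place translates $\psi_j$ of a smooth mean-zero bump in disjoint unit cubes. Take $E=0$ and $w=-c\sum_j\operatorname{sign}(\xi(\psi_j))\psi_j$ with $c$ small. This gives $\mathbb E\Phi_S\le-c'\ell^d$. Define $\kappa_\ell(S)=-\mathbb E\Phi_S/(d|\mathbb T|)$, computed at unit intensity.

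*Step 2: the vector $v^S$ is small.* For a unit vector $b\in L^2$ let $F(t)=\inf_{\mathcal C_S}\{\mathcal I-t(b,v)\}$. By (3.6), $-t^2/2\le F(t)-F(0)+t(b,v^S)\le0$. Hence for $t>0$,
$$|(b,v^S)|\le\frac t4+\frac{|F(t)-F(-t)|}{2t}.\tag{3.8}$$
Let $b$ range over the nonconstant real Fourier modes in each component of $v$, and over the normalized constant matrices $e_ie_j^T+e_je_i^T$ and $e_ie_i^T-e_je_j^T$, $i\ne j$. Each of these is sent to $-b$ by a translation, a reflection or an exchange of coordinates. Thus $\mathbb EF(t)=\mathbb EF(-t)$ at unit intensity.

To treat variable intensity, put $\rho_\pm=1\pm1/\ell$, with centered processes $\xi_\pm$. The quantity $F(t)$ is a concave function of $\xi$. By superposition and Jensen's inequality, its mean at intensity $\rho$, or at unit intensity, lies between its means at $\xi_+$ and $\xi_-$. By thinning, $\xi_+$ is a conditional expectation of $(\rho_+/\rho_-)\xi_-$. Jensen's inequality and (3.7) therefore show that these two means differ by $O(\ell^{d-1})$.

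Adding a point changes $F(t)$ by at most $S\ell^2$. If a Poisson functional has increments bounded by $W$ and the total intensity is $\lambda$, then it deviates from its mean by $uW\sqrt\lambda$ with probability at most $2e^{-cu^2}$, for $u\le\sqrt\lambda$ (Wu, 2000). Put $\Xi=S\ell^{d-1/2}\log\ell$. Since $d\ge5$, it is likely that $F(t)$ is within $C\Xi$ of its mean at unit intensity. Taking $t=\Xi^{1/2}$ in (3.8), we obtain on a likely event
$$\|v^S\|_2^2\lesssim q^d\,\Xi,\qquad\big|\Phi_S+d\kappa_\ell(S)|\mathbb T|\big|\lesssim\Xi.\tag{3.9}$$

*Step 3: duality.* When $S$ is a large constant, the constraint on $|w|$ is redundant. By (3.9), the constraint on $|E|$ has fixed slack along minimizing sequences. Convexity then gives $\Phi=\Phi_S$. Mollifying a near-minimizer at scale $\ell^{-C}$ produces a tame feasible pair $(w,E)$ with $|E|\le1$ and $\mathcal I(w,E)\le\Phi+1$.

The pair $(0,0)$ is strictly feasible. By the Lagrange multiplier theorem (Luenberger, 1969, Section 8.3), there is a measure $M\ge0$ such that the unconstrained infimum of $\mathcal I-\int M:H$ equals $\Phi$. Since this Lagrangian is bounded below, its linear part depends only on $v$. So for some $v^*=(v_1^*,v_2^*)$ in the range of $v$ it equals
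$$\tfrac12\|v\|_2^2-(v^*,v)-\int\operatorname{tr}M .$$
It follows that $v_2^*$ is the projection of $M$ onto $\mathcal E$, and that
$$\partial\partial M=\xi+f,\qquad f=\Delta v_1^*-\frac{\xi(\mathbb T)}{|\mathbb T|},\qquad\int\operatorname{tr}M=-\Phi-\tfrac12\|v^*\|_2^2 .$$
Our near-minimizer satisfies $\int M:H+\frac12\|v-v^*\|_2^2\le1$. We have therefore constructed a state.

Now let $S$ be general and suppose that $|w|\le S\ell^2$. Then $\Phi\le\Phi_S\le\Phi+1$, and $\|v-v^S\|_2^2\le2$ by (3.6). So (3.9) controls $Pw$, $E$, $v_1^*$ and $PM-\kappa_\ell(S)I$. Passing to supremum norms and derivatives costs only powers of $q$. It is also likely that $|\xi(\mathbb T)|\le\Lambda\ell^{d/2}$. Finally, smoothing at a scale $s\ge s_1$ makes the modes of degree above $q$ negligible. This proves (3.5). ∎

Taking $S=C$ shows that $\theta=a/4$ is admissible. Let $\theta^*\in(0,1/2]$ be the supremum of the admissible exponents.

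**Lemma 3.6.** *There is $\kappa\in(0,\infty)$ such that $\kappa_\ell=\kappa+O(\Lambda\ell^{-\theta})$ for every admissible $\theta$ and every associated family $\kappa_\ell$.*

*Proof.* Take correctors at scales $\ell\le\ell'\le2\ell$ for the same unit Poisson process. They may come from different families, in which case let $\theta$ be the smaller exponent. Multiplying $(w',E')$ by $j\in\{1/2,2\}$ changes the second slope to $jI$. Lemma 3.4 with $r=\ell/\log^2\ell$ gives
$$d(\kappa_\ell-\kappa'_{\ell'})(1-j)\lesssim\Lambda\ell^{-\theta},$$
where $\kappa'_{\ell'}$ is the constant of the second corrector. The two choices of $j$ give both signs. Summing over dyadic scales gives a common limit and the stated rate. The limit is positive and finite by Lemma 3.5. ∎

*Proof of Proposition 2.1.* Use the state of Lemma 3.5 with $S=C$. The function $w/(1+\|E\|_\infty)$ is feasible in the proposition, and $-\xi(w)\ge(d\kappa-o(1))|\mathbb T|$. Conversely, every feasible $\psi$ satisfies
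$$-\xi(\psi)=-\int M:D^2\psi+\int f\psi\le\int\operatorname{tr}M+o(\ell^d)=(d\kappa+o(1))|\mathbb T| .\qquad∎$$

Correctors with other slopes come from affine invariance. Write $A\in\mathcal A$ as $jT^2$, with $T$ symmetric positive definite and $\det T=1$. A corrector for the process $T\Pi$ gives the state
$$\big(T^{-1}M(T\cdot)T^{-1},\ jw(T\cdot),\ jTE(T\cdot)T,\ f(T\cdot)\big)$$
for $\Pi$, with slope $A$. An isotropic Gaussian is the convolution of a sufficiently narrow Gaussian of any fixed shape with another Gaussian. So this state satisfies (3.2) up to constants and logarithms, with $\kappa_\ell I$ replaced by
$$\bar M(A)=\kappa(\det A)^{1/d}A^{-1}=\kappa I-\kappa(A-I)^\circ+O(|A-I|^2).\tag{3.10}$$

### 3.3. Comparison with the fourth-order equation

Let $\Psi(u)=u^2/(1+u)$ for $u\ge0$. This function is convex and increasing, $\Psi(\lambda u)\le\lambda^2\Psi(u)$ for $\lambda\ge1$, and
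$$tu\le\delta\Psi(u)+\delta^{-1}t^2(1+u).\tag{3.11}$$

Given a center $x_0$ and a length $G$, put
$$R'=G\log^{C_*}N,\qquad\Omega=B(x_0,3R'\log^2N),$$
where $C_*=C_*(d)$ is chosen below. Let $\langle F\rangle=\int\chi F$, where $\chi$ is the probability density proportional to $\exp\{-(1+|x-x_0|^2/R'^2)^{1/2}\}$. Then $R'|\nabla\chi|+R'^2|D^2\chi|\lesssim\chi$, and $\langle F_s\rangle\asymp\langle F\rangle$ for $F\ge0$ and $s\lesssim R'$.

**Proposition 3.7.** *Fix $\theta\in(0,\theta^*)$ and $c>0$. On a likely event the following holds simultaneously for all $|x_0|\le N^C$ and all parameters with*
$$N^c\le r_1\le\delta R,\qquad R\le G\le N^C,\qquad Gr_1^3\le R^4,\qquad r_1^{-\theta}\le\epsilon\le\delta\le N^{-c}.$$
*Let $(M,w,E,f)$ be a state with slope $I$ on $\Omega$. Let $\varphi\in C^2(\mathbb R^d)$ and its derivatives be tame, and put $z=w-\varphi$. Suppose that on $\Omega$,*
$$|\rho-1|\le\frac1{r_1\log^3N},\qquad r_1^2|f|+|E|+r_1|\nabla E|\le\epsilon,\qquad|D^2\varphi|\le\delta,\qquad|z|\le G^2,$$
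$$f+\kappa'\Delta^2\varphi=R^{-4}z+\zeta,$$
*with $\zeta$ tame. Define*
$$m=M-\kappa I+\kappa(D^2\varphi)^\circ,\qquad k=D^2z,\qquad X(s)=\big\langle\Psi(|m_s|+|k_s|)\big\rangle .$$
*Then*
$$R^{-4}\langle z^2\rangle+X(r_1)\lesssim\Lambda\big(\delta^{-1}\epsilon^2+\delta\langle|D^2\varphi|^2\rangle+R^4\langle\zeta^2\rangle\big).\tag{3.12}$$

*Proof.* Pointwise statements below refer to $B(x_0,2R'\log^2N)$. Its complement contributes negligibly to all averages. Put $\sigma=\epsilon^2r_1\ge r_1^{1-2\theta}$.

The likely event has two parts. First, Bernstein's inequality and a union bound give
$$|\xi_s|\le\Lambda s^{-d/2},\qquad1\le s\le N^C.\tag{3.13}$$
Second, choose an admissible exponent larger than $\theta$ and take a union bound over a polynomially fine net of points, scales and slopes. Correctors at scale $Cr\log^2N$ then provide, for every $x$, every $r\in[2\sigma,r_1]$ and every $A$ in the net, a second state in Lemma 3.4 with slope $A$ and $B=\bar M(A)$. Rounding $A$ to the net is absorbed in the errors below. The rest of the proof is deterministic.

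Define
$$Y=\sup_{0<s\le r_1}\frac s{r_1}X(s),\qquad S^2=\langle|D^2\varphi|^2\rangle,\qquad Q=\Big(\delta+\frac G{R'}\Big)Y+\frac{\epsilon^2}\delta+\delta S^2+R^4\langle\zeta^2\rangle .$$
We shall show that $Y\lesssim\Lambda Q$, with $\Lambda$ independent of $C_*$.

Jensen's inequality gives $X(s')\lesssim X(s)$ for $s\le s'\lesssim R'$. Positivity of $M$ and $\nu$ gives $\langle\operatorname{tr}M+\nu\rangle\lesssim1+X(r_1)$. Consequently $Y$ is finite, and for $s\le r_1$,
$$X(s)+\langle\alpha(s)\rangle+\langle\operatorname{tr}M+\nu\rangle\lesssim1+Y,\qquad\langle\Psi(\alpha(s))\rangle\lesssim\frac{r_1}sY+S^2.\tag{3.14}$$
For the second bound we used $s|\nabla M_s|\lesssim|M_{s/2}-\kappa I|_{2s}$.

Fix $r\in[2\sigma,r_1]$ and put $t^2=\sigma/r=\epsilon^2r_1/r$.

*Step 1: the right side of (3.4).* Apply (3.11) to $(\sigma/s)^{1/2}\alpha(s)$, and use (3.14) and $\epsilon^2/\delta\le\delta$. This gives $\langle\mathcal R\rangle\lesssim\Lambda(r_1/r)Q$. Integration by parts gives
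$$|\langle\operatorname{div}\mathcal J_r(M,D^2w)\rangle|\lesssim\frac1{R'}\int_0^r\big\langle s|\nabla M_s||D^2w_s|\big\rangle\,ds .\tag{3.15}$$
By tameness, the range $s<N^{-C}$ contributes at most $\epsilon^2$.

Let $C_0$ be a large constant. Where $\nu_s\le C_0$, the product in (3.15) is $O(\Psi(\alpha(s)))$.

Since $|z|\le G^2$ and $|D^2\varphi|\le1$, we have $\nu_u\le C_0$ for $G\le u\le2G$. At a point where $\nu_s>C_0$, let $u$ be the largest of $s,2s,4s,\dots$ with $u\le G$ and $\nu_u>C_0$. Then $s\nu_s\le2u\nu_{2u}\lesssim u$ by Lemma 3.1. The set $\{\nu_s>C_0\}$ therefore contributes at most a constant times
$$\sum_{u=2^js\le G}u\,\big\langle(\operatorname{tr}M)_{2s}\mathbf 1\{\nu_u>C_0\}\big\rangle .$$
By (3.1), $\mathbf 1\{\nu_u>C_0\}\lesssim[\mathbf 1\{\nu_{2u}>cC_0\}]_u$. Moving this smoothing onto the other factor bounds the average by
$$C\big\langle(\operatorname{tr}M)_{3u}\mathbf 1\{\nu_{2u}>cC_0\}\big\rangle\lesssim X(3u)+X(2u)\lesssim X(u).$$
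Here we used that $|k_{2u}|\ge1$ on the indicated set when $C_0$ is large. Since $uX(u)\lesssim GY$ for $u\le G$, the sum is $O(\Lambda GY)$. This sum bounds the contribution to $s\langle s|\nabla M_s||D^2w_s|\rangle$. Altogether,
$$\big\langle s|\nabla M_s||D^2w_s|\big\rangle\lesssim S^2+\Lambda GY/s,$$
and (3.15) is $O(\Lambda Q)$.

*Step 2: choice of the slope.* Put $Z=\int_{r^2}^{R^2}e^{u\Delta}\xi\,du$, so that $\Delta Z=\xi_R-\xi_r$. By (3.13) and $d\ge5$, we have $|Z|\lesssim\Lambda r^{-1/2}\lesssim t$. Define
$$\tilde m=m_r+ZI,\qquad W=|\tilde m|+|k_r|,\qquad b=\kappa k_r^\circ-\tilde m,\qquad T=\frac{|b|^2}{1+W}.$$
At each point apply Lemma 3.4 with slope $A=I+D^2\varphi_r+a$, where $a=c'b/(1+W)$ and $c'$ is a small constant. By (3.10),
$$M_r-M_r'=\tilde m+\kappa a^\circ+O(|a|^2+|D^2\varphi_r|^2+t),\qquad H_r-H'_r=k_r-a+O(t).$$
The product of these two matrices is
$$\tilde m:k_r+a:b+O\big(|a|^2(1+W)\big)+O\big((t+|D^2\varphi_r|^2)(W+t)\big).$$
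For small $c'$, the second and third terms together are at least $c'T/2$. By (3.11), the last term is
$$O\big(\delta\Psi(W)+\delta^{-1}t^2(1+W)+\delta|D^2\varphi_r|^2\big).$$
The resulting pointwise inequality no longer involves the corrector. Averaging it and using Step 1, we obtain
$$\langle\tilde m:k_r\rangle+\tfrac{c'}2\langle T\rangle\le C\Lambda(r_1/r)Q.\tag{3.16}$$

*Step 3: the equation.* Since $\kappa\,\partial\partial(D^2\varphi)^\circ=\kappa'\Delta^2\varphi$,
$$\partial\partial\tilde m=R^{-4}z_r+\tilde\zeta,\qquad\tilde\zeta=\zeta_r+\xi_R,\qquad R^4\langle\tilde\zeta^2\rangle\lesssim\Lambda Q.\tag{3.17}$$
Put $V=R^{-4}\langle z_r^2\rangle$. Testing (3.17) against $\chi z_r$ gives
$$V+\langle z_r\tilde\zeta\rangle\le\langle\tilde m:k_r\rangle+C\frac G{R'}\Big\langle|\tilde m|\Big(\frac{|\nabla z_r|}G+\frac{|z_r|}{G^2}\Big)\Big\rangle .$$
The inner parenthesis is bounded, because $|z|\le G^2$ and $D^2z\ge-3I$ on $\Omega$. Jensen's inequality and the identity
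$$\nabla z_r=\nabla e^{G^2\Delta}z_r-\int_0^{G^2}\nabla e^{u\Delta}\operatorname{tr}k_r\,du$$
give $\langle\Psi(|\nabla z_r|/G)\rangle\lesssim V+X(r)$. So the last average is $O(X(r)+t^2+V)$. Together with (3.16) and the Cauchy–Schwarz inequality, this yields
$$V+\langle T\rangle\lesssim\Lambda(r_1/r)Q.\tag{3.18}$$

*Step 4: ellipticity.* By (3.17), $\kappa'\Delta^2z_r=\partial\partial b+R^{-4}z_r+\tilde\zeta$. Insert this in the identity
$$k_r=D^2(1-R^2\Delta)e^{R^2\Delta}z_r+\int_0^{R^2}u\,D^2e^{u\Delta}\Delta^2z_r\,du .$$
The range $u<N^{-C}$ contributes at most $\epsilon$. The kernel of $D^je^{u\Delta}$ has $L^1$ norm $O(u^{-j/2})$ and Gaussian decay. Jensen's inequality therefore gives
$$\langle\Psi(|k_r|)\rangle\lesssim\Lambda\big(\langle\Psi(|b|)\rangle+V+Q\big).$$
Since $W\lesssim|b|+|k_r|$, the same bound holds for $\langle\Psi(W)\rangle$. Considering the cases $W\le1$ and $W>1$ shows that $\Psi(|b|)\lesssim\lambda^{-1}T+\lambda\Psi(W)$ for $0<\lambda\le1$. Take $\lambda$ to be a sufficiently negative power of $\log N$. Then (3.18) gives $X(r)\lesssim\Lambda(r_1/r)Q$.

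*Step 5: conclusion.* For $s<2\sigma$, (3.14) gives $(s/r_1)X(s)\lesssim\epsilon^2(1+Y)\lesssim Q$. Thus $Y\lesssim\Lambda Q$. Choose $C_*$ so large that the term $(\delta+G/R')Y$ can be absorbed. Then $Y$ and, by (3.18), $R^{-4}\langle z_{r_1}^2\rangle$ are bounded by the right side of (3.12).

Finally, $z_{r_1}-z=2\int_0^{r_1}s\operatorname{tr}k_s\,ds$ and $s|k_s|\lesssim G$. Hence $\langle s^2|k_s|^2\rangle\lesssim sGX(s)\le r_1GY$, and $\langle(z-z_{r_1})^2\rangle\lesssim r_1^3GY\le R^4Y$. ∎

### 3.4. Regularity and the optimal exponent

**Proposition 3.8.** *Fix $\theta\in(0,\theta^*)$ and $c,\tau>0$. On a likely event the following holds. Let $N^c\le R_0\le N^C$, $|x_0|\le N^C$ and $S_0\le N^{-c}$. Suppose that a state with slope $I$ on $B(x_0,R_0)$ satisfies there*
$$|\rho-1|\le\Lambda/R_0,\qquad R_0^{-2}|w|+R_0^2|f|+|E|+R_0|\nabla E|\le S_0 .$$
*Then on $B(x_0,R_0/2)$, for $1\le s\le R_0N^{-\tau}$,*
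$$|M_s-\kappa I|+|D^2w_s|+s^{-1}|\nabla w-\nabla w_s|+s^{-2}|w-w_s|\le N^\tau(S_0+s^{-\theta}).\tag{3.19}$$

*Proof.* Put $s_0=N^{\tau_1}$ and $\delta=N^{-\tau_2}$. Here $\tau_1$ is small compared with $\tau$ and $c$, and $\tau_2$ is small compared with $\theta\tau_1$. Fix $x\in B(x_0,3R_0/4)$ and define
$$\mathcal O(P)=P^{-2-d/2}\inf_{l\text{ affine}}\|w-l\|_{L^2(B(x,P))}.$$

Suppose that for some $P\in[s_0,R_0/4]$,
$$\mathcal O(P)\le\delta^{-3}(S_0+P^{-\theta}).\tag{3.20}$$
Then $\mathcal O(P)\le\delta^{d+4}$. Let $l$ attain the infimum and put $\tilde w=(w-l)\mathbf 1_{B(x,P/2)}$. Part 2 of Lemma 3.1 gives $|\tilde w|\lesssim\delta^4P^2$.

Set $R=G=P/(24\log^{C_*+2}N)$. Let $\mathcal G=(1+\kappa'R^4\Delta^2)^{-1}$, which is convolution with a dilate of $K$, and put $\varphi=l+\mathcal G\tilde w$. Then $|D^2\varphi|\le\delta$, and $|w-\varphi|\le G^2$ on $B(x,P/2)$. Proposition 3.7 applies at every center in $B(x,P/4)$, with
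$$r_1=\delta R,\qquad\epsilon=S_0+r_1^{-\theta},\qquad\zeta=f .$$
Since $\langle|D^2\varphi|^2\rangle\lesssim\Lambda\mathcal O(P)^2$, the right side of (3.12) is $O(\Lambda\mathfrak e^2)$, where
$$\mathfrak e=\delta^{1/2}\mathcal O(P)+\delta^{-1}(S_0+P^{-\theta}).$$
A covering argument gives $\|\tilde w-\mathcal G\tilde w\|_{L^2(B(x,P/4))}\lesssim\Lambda P^{2+d/2}\mathfrak e$. By the exponential decay of $K$, the same bound holds on $B(x,P/8)$ for
$$\tilde w-\mathcal G^d\tilde w=\sum_{i=0}^{d-1}\mathcal G^i(\tilde w-\mathcal G\tilde w).$$
The kernel of $D^2\mathcal G^d$ is square integrable, so $\|D^2\mathcal G^d\tilde w\|_\infty\lesssim\Lambda\mathcal O(P)$. With $j=\delta^{-1/(d+4)}$, Taylor's formula gives
$$\mathcal O(P/j)\lesssim\Lambda\mathcal O(P)+\Lambda j^{2+d/2}\mathfrak e\lesssim\Lambda\big(\mathcal O(P)+\delta^{-3/2}(S_0+P^{-\theta})\big).$$

Start from $\mathcal O(R_0/4)\lesssim S_0$. Only a bounded number of steps is needed to reach $s_0$, so the accumulated factor remains a power of $\log N$. Intermediate radii cost a further factor $\delta^{-1/2}$. Hence (3.20) holds for all $P\in[s_0,R_0/4]$.

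For each such $P$, use (3.12) with center $x$. Jensen's inequality gives $\Psi(|m_R|+|k_R|)(x)\lesssim\Lambda X(r_1)\lesssim\Lambda\mathfrak e^2$. Also $|D^2\varphi_R(x)|\lesssim\Lambda\mathcal O(P)$. Thus for $s_0\le s\le R_0N^{-\tau}$,
$$|M_s-\kappa I|+|D^2w_s|\lesssim\delta^{-3}(S_0+s^{-\theta})\quad\text{on }B(x_0,3R_0/4).$$
For $1/2\le s<s_0$, positivity gives $[\operatorname{tr}M+\nu]_s\lesssim s_0^d$. This proves the bounds on the first two terms of (3.19), with $\tau/2$ in place of $\tau$.

For the last two terms, use Lemma 3.1 at scale one. Then use $w_s-w_1=2\int_1^su\,\Delta w_u\,du$ and $u|\nabla\Delta w_u|\lesssim|D^2w_{u/2}|_{2u}$. ∎

Regularity can now be applied to the periodic states themselves, and this improves the correctors.

**Proposition 3.9.** $\theta^*=1/2$.

*Proof.* Suppose that $\theta^*<1/2$. In Lemma 3.5 take $q=\ell^a$, with $a<\theta^*/2$ so small that also $q^{C_1+1}\le\ell^{(1/2-\theta^*)/2}$. Let $\theta\in(\theta^*/2,\theta^*)$ and $0<\tau<a/4$. Then $\omega(S)\le S/q$ for all $S\ge\ell^{-\theta}$.

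By (3.5) with $S=C$ and Lemma 3.1, $|w|\le|w_{s_1}|+Cs_1^2\le\ell^2/q$. Suppose that $|w|\le S\ell^2$ is likely for some $S\in[\ell^{-\theta},1/q]$. The periodized process is Poisson on each ball of radius $\ell$. By (3.5), Proposition 3.8 applies on these balls with $S_0=2S$, and gives
$$|w|\le\ell^2\omega(S)+\ell^\tau(2S+s_1^{-\theta})s_1^2\le2S\ell^2/q .$$
After a bounded number of repetitions we reach $S=\ell^{-\theta}$. Put $\kappa_\ell=\kappa_\ell(\ell^{-\theta})$.

For $s\ge s_1$, the left side of (3.5) is at most $\ell^{-\theta}/q$. Comparing this with (3.19) at $s=s_1$ gives $|\kappa_\ell-\kappa|\lesssim\ell^\tau s_1^{-\theta}$. Hence
$$|M_s-\kappa_\ell I|+|D^2w_s|\lesssim\ell^\tau s^{-\theta},\qquad1\le s\le s_1.$$
These bounds imply (3.2) with $\sigma=\ell^{3\tau}(\ell/q)^{1-2\theta}$. So the exponent $\theta+a(1/2-\theta)-3\tau/2$ is admissible. It exceeds $\theta^*$ when $\theta$ is close to $\theta^*$ and $\tau$ is small, a contradiction. ∎

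### 3.5. Proofs for the maximum likelihood estimator

*Proof of Theorem 2.2.* Put $N=n$ and $\gamma=\beta-2$. Fix $\theta\in(\gamma,1/2)$, which is allowed by Proposition 3.9. By compactness we may assume that $D$ is a ball whose closed concentric dilate $4D$ lies in $U$.

*Step 1: the likelihood equations.* Carpenter et al. (2018) bound the squared Hellinger error of $\hat p_n$ by $n^{-2/(d+3)}$ times a power of $\log n$, with probability tending to one. By part 2 of Lemma 3.1, for some $c_0=c_0(d)\in(0,1/(2d))$ we then have
$$\sup_{3D}|\hat g_n-g_0|\le n^{-c_0}/2 .$$
We work on this event. We may also assume that $\sum_i|X_i|^2\le n^2$.

Let $\mu=\sum_i\delta_{X_i}-n\hat p_n\,dx$, and let $\bar g$ be the maximum of the affine pieces of $\hat g_n$. Differentiate (1.1) along $\hat g_n+t\psi$ and along $(1+t)\hat g_n$. This shows that $\mu(\bar g)=0$, and that $\mu(\psi)\ge0$ for every continuous convex $\psi$ on a closed ball containing the data.

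Thus $D^2\psi\mapsto\mu(\psi)$ is a well-defined positive functional on the continuous Hessians on that ball. This space contains $I$, an interior point of the cone of positive semidefinite fields. Krein's extension theorem and the Riesz representation theorem give a measure $M\ge0$ with
$$\partial\partial M=\mu,\qquad\int\operatorname{tr}M=\mu(|\cdot|^2/2)\le n^2 .$$

Let $g^\flat$ be the maximum of those affine pieces that are active somewhere in $2D$. Its Lipschitz constant is $O(1)$. Let $g^\sharp$ be its symmetric mollification at scale $n^{-10}$. The convex function $\psi=\max(\bar g,g^\sharp)$ equals $g^\sharp$ on $2D$, and $0\le\psi-\bar g\lesssim n^{-10}$ everywhere. Mollifying $\psi$ and applying Fatou's lemma gives
$$\int_{\operatorname{int}(2D)}M:D^2g^\sharp\le\mu(\psi)=\mu(\psi-\bar g)\lesssim n^{-9}.$$

*Step 2: rescaling.* Let $x$ range over a net of mesh $n^{-10/\gamma}$ in $\frac32D$. Put
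$$L=\frac{(np_0(x))^{1/(2d)}}{(\det\Sigma(x))^{1/(4d)}}\asymp h_n^{-1},\qquad T=L^{-2}\Sigma(x)^{-1/2}.$$
In the coordinate $y$ of the point $x+Ty$, a Poisson process of intensity $np_0$ has the bounded intensity $\rho(y)=p_0(x+Ty)/p_0(x)$. Our sample is this process conditioned to have $n$ points, an event of probability at least $cn^{-1/2}$. The events in Propositions 3.7 and 3.8 therefore remain likely, simultaneously for all $x$ in the net.

Define
$$w(y)=L^4\{g^\sharp(x+Ty)-g_0(x)-\nabla g_0(x)\cdot Ty\}-|y|^2/2 ,$$
and define $w^0$ in the same way from $g_0$. Transport $M$ to the new coordinate and multiply it on both sides by $T^{-1}$. This gives a state $(M,w,0,f)$ with slope $I$ on $B(0,cL^2)$, where $f=\rho(1-e^{g_0-\hat g_n})$. On this ball, $|\rho-1|\lesssim|y|/L^2$, and $\zeta:=f-L^{-4}(w-w^0)$ satisfies
$$|\zeta|\lesssim\frac{|w-w^0|}{L^4}\Big(\frac{|y|}{L^2}+\frac{|w-w^0|}{L^4}\Big)+n^{-10}.\tag{3.21}$$

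Let $\varphi=(1+\kappa'L^4\Delta^2)^{-1}(w^0\mathbf 1_{B(0,cL^2)})$ and $z=w-\varphi$. Recall that $K$ preserves quadratics. On $B(0,cL^2/2)$ we have
$$f+\kappa'\Delta^2\varphi=L^{-4}z+\zeta,\qquad|\varphi-w^0|\lesssim L^{2-\gamma},\qquad|D^2\varphi(y)|\lesssim\Big(\frac{L+|y|}{L^2}\Big)^\gamma.\tag{3.22}$$
Up to negligible terms,
$$z(0)=L^4\{g^\sharp(x)-\mathcal K_ng_0(x)\},\qquad\nabla z(0)=L^4T\{\nabla g^\sharp(x)-\mathcal K_n\nabla g_0(x)\}.\tag{3.23}$$

Suppose now that on some concentric ball between $D$ and $\frac32D$,
$$|g^\sharp-g_0|\le Sh_n^2,\qquad\text{where }h_n^\gamma\le S\le n^{-c_0}h_n^{-2}.\tag{3.24}$$
By Step 1 this holds on $\frac32D$ with $S=n^{-c_0}h_n^{-2}$. Let $x$ be a net point in a fixed smaller concentric ball. Then $|w-w^0|+|z|\lesssim SL^2$ on every ball of radius $o(L^2)$ about the origin. We improve this bound at the origin.

*Step 3: large $S$.* Apply Proposition 3.7 with
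$$R=L,\qquad G=CL\max(1,S^{1/2}),\qquad r_1=n^{c_0/4},\qquad\epsilon=r_1^{-\theta},\qquad\delta=r_1^{-\gamma}.$$
Here $G\lesssim L^2n^{-c_0/2}$. By (3.21) and (3.22), on $\Omega$ we have
$$|\rho-1|\lesssim\Lambda n^{-c_0/2},\quad|f|\lesssim n^{-c_0},\quad|D^2\varphi|\lesssim\Lambda\delta^2,\quad|\zeta|\lesssim\Lambda n^{-c_0/2}G^2/L^4 .$$
So the hypotheses hold, and $\langle z^2\rangle\lesssim\Lambda\delta G^4$. Part 2 of Lemma 3.1 gives
$$|z(0)|\lesssim\Lambda\delta^{2/(d+4)}G^2\lesssim n^{-2c_1}\max(1,S)L^2$$
for some $c_1=c_1(d,\beta)\in(0,\gamma/(2d))$. If $S\ge n^{-c_1}$, this is $O(n^{-c_1}SL^2)$.

*Step 4: small $S$.* Let $S\le n^{-c_1}$. Choose $\delta=n^{-c_2}$ with $0<c_2<\min\{c_1,(\theta-\gamma)/(6d)\}$. Apply Proposition 3.7 with
$$R=G=L,\qquad r_1=\delta L,\qquad\epsilon=C\delta^2S .$$
The choice of $c_2$ ensures that $r_1^{-\theta}\le\epsilon\le\delta$. On $\Omega$,
$$|\rho-1|\lesssim\Lambda/L,\qquad L^2|f|\lesssim S,\qquad|D^2\varphi|\lesssim\Lambda S,\qquad L^2|\zeta|\lesssim\Lambda S/L .$$
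So the hypotheses hold, and $\langle z^2\rangle\lesssim\Lambda\delta S^2L^4$. With $s=\delta^{1/(d+4)}L$, the Cauchy–Schwarz inequality gives
$$|z_s(0)|+s|\nabla z_s(0)|\lesssim\Lambda(L/s)^{d/2}\delta^{1/2}SL^2=\Lambda Ss^2 .$$
Next apply Proposition 3.8 with $R_0=L$, $S_0=CS$ and a small $\tau$. Since $s^{-\theta}\lesssim S$ and $|D^2\varphi|\lesssim\Lambda S$, it gives
$$|z-z_s|(0)+s|\nabla z-\nabla z_s|(0)\lesssim n^\tau Ss^2 .$$
Consequently, for some small $c_3=c_3(d,\beta)\in(0,c_1)$,
$$|z(0)|+L|\nabla z(0)|\le n^{-c_3}SL^2.\tag{3.25}$$

*Step 5: iteration.* By Steps 3 and 4 and (3.22), the bound (3.24) holds on any smaller concentric ball with $S$ replaced by $C(h_n^\gamma+n^{-c_3}S)$. After a bounded number of repetitions it holds with $S=Ch_n^\gamma$ on a ball larger than $D$. Then (3.25) and (3.23) give both assertions of the theorem for $g^\sharp$ at the net points.

The functions $\hat g_n$, $\mathcal K_ng_0$ and $\mathcal K_n\nabla g_0$ vary by $O(n^{-9})$ between neighboring net points. It remains to treat subgradients. By (3.19) with $s=1$, the rescaled $\hat g_n$ is within $O(n^\tau)$ of the affine function $w(0)+\nabla w(0)\cdot y$ on $B(0,2)$. By convexity, its subgradients on $B(0,1)$ are within $O(n^\tau)$ of $\nabla w(0)$. In the original coordinates this error is $O(n^\tau h_n^2)$, which is $o(h_n^{\beta-1+\eta})$ for small $\tau$ and $\eta$. ∎

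*Proof of Theorem 2.3.* We may assume that $\beta<5/2$, and use the rescaling above with $S=Ch_n^\gamma$. Let $\tau'>0$ be small and put $s=n^{2\tau'/\theta}$. By (3.19), every second difference of $w$ with a step of length $s$ inside $B(0,3s)$ is
$$O\big(n^{\tau'}(S+s^{-\theta})s^2\big)=o(s^2).$$
If the rescaled $\hat g_n$ were affine on a segment of length $2s$ in this ball, one such difference would equal $-s^2+O(1)$. So every affine segment meeting $D$ has length $O(sL^{-2})=O(n^{-1/d+2\tau'/\theta})$. ∎

*Proof of Corollary 2.4.* Let $\beta<5/2$. Since $K$ preserves quadratics, Taylor's formula gives $|\mathcal K_ng_0-g_0|\lesssim h_n^\beta$ and $|\mathcal K_n\nabla g_0-\nabla g_0|\lesssim h_n^{\beta-1}$ on compact subsets of $U$. The bound for $\hat p_n$ follows from Theorem 2.2.

Uniform convergence and convexity place every $\hat x_n$ in a small ball about $x_*$. On that ball $|\nabla g_0(x)|\gtrsim|x-x_*|$. Since $0\in\partial\hat g_n(\hat x_n)$, the bound for the mode follows as well. For part 2, apply part 1 with exponents approaching $5/2$. ∎

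*Proof of Corollary 2.5.* Here $\Sigma(0)=I$ and $B_n(0)=bh_nI$. By (2.1), for $a>0$,
$$\int K(y)(y_1)_+^a\,dy=\tfrac12\Gamma(a+1)\cos(\pi a/4).$$
The first limit follows from Theorem 2.2 and the case $a=\beta$.

Corollary 2.4 gives $\hat x_n=o_P(h_n)$. The case $a=\beta-1$ then yields
$$\mathcal K_n\nabla g_0(\hat x_n)=\hat x_n+\tfrac12(bh_n)^{\beta-1}\Gamma(\beta+1)\cos\frac{\pi(\beta-1)}4\,e_1+o_P(h_n^{\beta-1}).$$
By Theorem 2.2, the left side is $o_P(h_n^{\beta-1})$. ∎
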